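\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Global solutions in high dimensions]{Classification of global solutions to the Alt--Phillips problem in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B08, 35R35, 35J61}
\keywords{Alt--Phillips problem, classification of global solutions, logarithmic Sobolev inequality}

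\begin{abstract}
Global solutions to the obstacle problem have been classified in every dimension. For the Alt--Phillips equation $\Delta u=u^{\gamma-1}$ with $1<\gamma<2$ the question is open even for homogeneous solutions, and non-radial ones exist when $\gamma$ is large. We prove that, for every $\gamma\in(1,2)$, this complexity is confined to a bounded number of variables. A global solution that depends on at least $N(\gamma)$ variables belongs to one of two families, which are the counterparts of the ellipsoids and the paraboloids, and it is radial if it is homogeneous. The critical dimension is exponential in $1/(2-\gamma)$ as $\gamma\to2$: we prove upper and lower bounds of this order. The main tool is a form of the Gaussian logarithmic Sobolev inequality for large orthonormal families.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study global solutions of the Alt--Phillips equation \cite{AP}
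\begin{equation}\label{AP}
\Delta u=\beta(\beta-1)u^{\gamma-1},\quad u\ge0,\quad\text{in }\R^n,\qquad 1<\gamma<2,\quad \beta=\frac2{2-\gamma}.
\end{equation}
The constant in \eqref{AP} is a normalisation, chosen so that the \emph{half-space solutions} are $(x\cdot e)_+^\beta$ with $|e|=1$. The endpoint $\gamma=1$ is the obstacle problem, for which there is a complete answer.

\begin{theorem}[Sakai \cite{Sakai}; Eberle, Figalli and Weiss \cite{EFW}]\label{thm:obstacle}
Let $n\ge2$ and let $u\ge0$ solve $\Delta u=\chi_{\{u>0\}}$ in $\R^n$. If $\{u=0\}$ has non-empty interior, then it is a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.
\end{theorem}

The case $n\geq6$ was settled first, in \cite{ESW}. Salib and Weiss \cite{SW} later gave a proof for unbounded coincidence sets in the plane that uses no complex analysis, with a view to problems where that tool is not available.

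Equation \eqref{AP} is such a problem, and the classification of its global solutions is described in \cite{JMSTX} as largely unresolved. The first obstruction is that the possible blow-down limits are not known. These are the \emph{cones}, that is, the non-zero $\beta$-homogeneous solutions. Besides the half-space solutions, the obvious ones are
\begin{equation}\label{Uk}
U_k(x)=\Big(\frac{\beta-1}{\beta+k-2}\Big)^{\beta/2}|x'|^\beta,\qquad x=(x',y)\in\R^k\times\R^{n-k}.
\end{equation}
Cones are convex \cite{Bon,WY}. In the plane they solve an ordinary differential equation \cite{BBLT}, which has further solutions with dihedral symmetry when $\gamma$ is large. In higher dimensions the closest earlier result is due to Savin and Yu \cite{SY}: for fixed $n$ and $\gamma\to1$, cones concentrate around the limits of the half-space solutions and of the $U_k$. For uniqueness of blow-ups at certain cones see \cite{CT}, and for $\gamma<1$ see \cite{SY2,FR}.

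In most free boundary problems, new singular cones appear as the dimension grows. We show that the opposite happens for \eqref{AP}: for every fixed $\gamma$, the problem becomes rigid in high dimensions.

We first describe the solutions that survive. Given $k\geq2$, let $\mu_j$ be the positive root of
\begin{equation}\label{muj}
\mu_j(\mu_j+k-2)=(\beta-2)(\beta+k-2)+j(j+k-2),\qquad j=0,1,2,\dots
\end{equation}

\begin{theorem}[Ellipsoidal and paraboloidal solutions]\label{thm:families}
Let $k\ge2\beta$, let $Q$ be a symmetric $k\times k$ matrix with zero trace, and consider the expansion
\begin{equation}\label{expansion}
u(x)=U_k(x)+|x'|^{\mu_2-2}\,x'\cdot Qx'+o(|x|^{\mu_2})\qquad\text{as }|x|\to\infty.
\end{equation}
\begin{enumerate}[(i)]
\item The even global solutions in $\R^k$ that satisfy \eqref{expansion} form an ordered family $(E_{Q,c})_{c\in\R}$, with $E_{Q,c}-E_{Q,\tilde c}=(c-\tilde c)|x|^{\mu_0}+o(|x|^{\mu_0})$. Their coincidence sets are compact, and possibly empty.
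\item For each $b>0$ there is a global solution $P_{Q,b}$ in $\R^k\times\R$ that is even in $x'$ and satisfies \eqref{expansion} and $\p_yP_{Q,b}=-b|x'|^{\mu_0}+o(|x|^{\mu_0})$. It is unique up to translations in $y$. It is non-increasing in $y$, and its coincidence set is unbounded and has non-empty interior.
\end{enumerate}
All these solutions are convex, and are invariant under every orthogonal map of $x'$ that commutes with $Q$.
\end{theorem}

We call a solution \emph{cylindrical} if $\p_eu\equiv0$ for some $e\ne0$. Every non-zero solution is obtained from a non-cylindrical one by adding variables on which it does not depend. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $1<\gamma<2$ and
\[
n\ge N(\gamma):=\frac1{\gamma-1}\exp\Big(\frac C{2-\gamma}\Big).
\]
Then every non-cylindrical global solution of \eqref{AP} in $\R^n$ is, up to a rigid motion, one of the solutions $E_{Q,c}$ with $k=n$ or $P_{Q,b}$ with $k=n-1$. In particular, the only non-cylindrical cone is the radial cone $U_n$.
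\end{theorem}

No growth, symmetry or asymptotic condition is assumed. Blow-ups at free boundary points of local solutions are cones \cite{AP,W}, so we also obtain a description of singularities that does not depend on the ambient dimension.

\begin{corollary}
In every dimension, a blow-up of a solution to the Alt--Phillips equation at a free boundary point is either a rotation of some $U_k$ or a function of fewer than $N(\gamma)$ variables.
\end{corollary}

The exponential growth of $N(\gamma)$ cannot be avoided.

\begin{theorem}\label{thm:sharp}
If $(\beta-1)^2\le n\le\frac16(\ee/2)^{\beta-1}$, then there is a cone in $\R^n$ that is positive outside the origin and is not radial.
\end{theorem}

Let $n_*(\gamma)$ be the least dimension from which the conclusion of Theorem \ref{thm:main} holds. The two theorems show that $\log n_*(\gamma)$ is comparable to $1/(2-\gamma)$ as $\gamma\to2$. We do not classify the solutions in fewer than $N(\gamma)$ variables, and we do not claim that the factor $1/(\gamma-1)$ is needed.

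As in \cite{EFW,SW}, the proof identifies the blow-down of $u$, then the next terms at infinity, and finally shows that these determine $u$. For the obstacle problem the first of these steps is classical. Here it is the main difficulty.

To overcome it we use the $n$ partial derivatives of $u$. They are independent solutions of the linearised equation, and they grow at most like $|x|^{\beta-1}$. The three-phase Alt--Caffarelli--Friedman formula of \cite{SW} says that several functions with disjoint supports cannot all grow slowly. We need a statement of this kind for many \emph{orthogonal} functions, with constants independent of the dimension. Theorem \ref{thm:LSI} provides it: in Gaussian space, the energy of a large orthonormal family exceeds the energy of its modulus by almost one unit. Since $u^{\gamma-1}$ is a positive supersolution of degree $\beta-2$, exactly one unit is available. This forces the blow-down to be almost constant with respect to the Gaussian measure.

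The second difficulty is that almost constant cones are close to degenerate, because the quadratic modes are almost neutral. We show that such a cone has all the symmetries of its quadratic Hermite part. An integral identity, which is specific to $\gamma>1$, then shows that it is radial. A related identity appears in \cite{SY}.

Several ideas come from elsewhere. The random test functions in Section \ref{sec:LSI} are inspired by higher-order Cheeger inequalities \cite{LOT} and their use by Miclo \cite{Miclo}. The Gram determinant in Section \ref{sec:blowdown} follows Colding and Minicozzi \cite{CM}. Sections \ref{sec:growth} and \ref{sec:matching} adapt methods that are standard for minimal cones \cite{Simon,CHS,ES}.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the basic facts. Section \ref{sec:LSI} contains the inequality for orthonormal families, and Section \ref{sec:gap} the rigidity of almost constant cones. We combine them in Section \ref{sec:blowdown} to identify the blow-downs. In Section \ref{sec:growth} we prove that the blow-down is unique and is approached at a polynomial rate. Section \ref{sec:matching} matches solutions with Jacobi fields, and Section \ref{sec:conclusion} completes the classification. The appendices contain the proofs of Lemma \ref{lem:cones} and Theorem \ref{thm:sharp}.

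\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout,
\[
s=\beta-1,\qquad a=\beta-2>0,\qquad f(t)=\beta s\,t^{\gamma-1}.
\]
Solutions are of class $C^2$, and are analytic where they are positive. Their first and second derivatives vanish on the \emph{coincidence set} $\{u=0\}$. We write $S=\p B_1$ and $u_R(x)=R^{-\beta}u(Rx)$. The notation $\phi=O(R^\mu)$ or $\phi=o(R^\mu)$ refers to $\sup_{B_R}|\phi|$ as $R\to\infty$.

To a solution $u$ we associate
\[
v=u^{1/\beta},\qquad V=f'(u)=\frac{sa}{v^2},\qquad J=\Delta-V,
\]
with $V=\infty$ on $\{u=0\}$ and $\infty\cdot0=0$. In $\{u>0\}$ one computes
\begin{equation}\label{identities}
\begin{gathered}
v\Delta v=s(1-|\nabla v|^2),\qquad Jv^a=-2a\frac{|\nabla v|^2}{v^2}\,v^a,\\
J\p_eu=0,\qquad J\p_e\p_{e'}u=f''(u)\,\p_eu\,\p_{e'}u .
\end{gathered}
\end{equation}
Note that $f''<0$.

\subsection{Basic properties of global solutions}
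Since $f$ is increasing, the comparison principle holds, and the Dirichlet problem in a ball has a unique solution for continuous non-negative data.

\begin{lemma}[Basic properties]\label{lem:basic}
Let $u\not\equiv0$ be a global solution.
\begin{enumerate}[(i)]
\item Let $\phi$ be the difference of two solutions, or let $\phi=\p_eu$. Then $\phi_+$ and $\phi_-$ are subharmonic and $\Delta\phi^2\ge2|\nabla\phi|^2$. For $\phi=\p_eu$ we have $\Delta\phi^2=2|\nabla\phi|^2+2V\phi^2$ in distributions on $\R^n$.
\item We have $D^ju=O(R^{\beta-j})$ for $j=0,1,2$, and $\{u_R\}_{R\ge1}$ is precompact in $C^2_\loc$.
\item If $u(x_0)>0$, then $\max_{\p B_R(x_0)}u>U_n(Re_1)$ for every $R>0$.
\item The \emph{blow-downs} of $u$, that is, the limits of $u_R$ along sequences $R\to\infty$, form a connected set of cones.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In both cases $\phi\Delta\phi\ge0$ in the open set $\{\phi\ne0\}$. Test the equation for $\phi$ with $\operatorname{sign}(\phi)(|\phi|-\delta)_+$ times a cut-off function, and let $\delta\to0$.

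(ii) Let $m(R)$ be the mean of $u$ over $\p B_R$, which is non-decreasing in $R$. Jensen's inequality gives $m(R)\le u(0)+\frac{R^2}{2n}f(m(R))$, so $m(R)\le C(u(0)+R^\beta)$. Now use subharmonicity and Schauder estimates.

(iii) Otherwise $u\le U_n(\cdot-x_0)$ in $B_R(x_0)$ by comparison, and then $u(x_0)=0$.

(iv) With $F'=f$ and $F(0)=0$, the Weiss energy \cite{W}
\[
W(R)=\int_{B_1}\big(|\nabla u_R|^2+2F(u_R)\big)-\beta\int_Su_R^2
\]
satisfies $RW'(R)=2\int_S(x\cdot\nabla u_R-\beta u_R)^2$. It is bounded for $R\geq1$ by (ii), so the blow-downs are homogeneous. They are non-zero by (iii). They form a connected set because $R\mapsto u_R$ is a continuous curve with precompact range.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $w\ge0$ be continuous, subharmonic and of polynomial growth. If $|\{w>0\}\cap B_R|=o(R^n)$, then $w\equiv0$.
\end{lemma}

\begin{proof}
The mean value inequality gives $\sup_{B_R}w\le o(1)\sup_{B_{2R}}w$. Iterating, we see that $w$ vanishes or grows faster than every power.
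\end{proof}

\subsection{Gaussian inequalities}
We write $\Prob$ for the standard Gaussian measure on $\R^n$ and $\E$ for the integral against it. The Gaussian Sobolev space $H^1(\Prob)$ embeds compactly in $L^2(\Prob)$. Integration by parts reads
\[
\E[\nabla\phi\cdot\nabla\zeta]=-\E[\zeta(\Delta\phi-x\cdot\nabla\phi)].
\]
Let $\mathcal P_2$ be the space of polynomials of degree at most two. For $\phi\in H^1(\Prob)$, the Hermite expansion gives
\begin{equation}\label{poincare}
\E(\phi-\E\phi)^2\le\E|\nabla\phi|^2,\qquad\text{and}\qquad 3\,\E\phi^2\le\E|\nabla\phi|^2\ \text{ if }\phi\perp\mathcal P_2 .
\end{equation}
The logarithmic Sobolev inequality of Gross \cite{Gross} states that
\begin{equation}\label{gross}
\E[\phi^2\log\phi^2]-\E\phi^2\log\E\phi^2\le2\,\E|\nabla\phi|^2 .
\end{equation}
By Jensen's inequality it implies, for every bounded function $W$,
\begin{equation}\label{entropy}
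\E[W\phi^2]\le2\,\E|\nabla\phi|^2+\E\phi^2\,\log\E\ee^W .
\end{equation}

\subsection{Cones}
The following lemma is essentially known \cite{Bon,WY}. We give a short proof in Appendix \ref{app:cones}.

\begin{lemma}\label{lem:cones}
Every cone $u$ is convex. Either it is a half-space solution, or after a rotation it depends only on $x'\in\R^k$, for some $k\geq 1$, and is positive for $x'\ne0$.
\end{lemma}

For a cone, $v$ is the gauge function of a convex set, and so it is convex. Then \eqref{identities} gives $|\nabla v|\le1$. We measure how far a cone is from being constant by
\[
\eps(u)=\E|\nabla v|^2\in(0,1].
\]
This quantity does not change when we add variables. It is continuous under locally uniform convergence of cones, because gradients of convex functions converge almost everywhere.

For a half-space solution, $\eps(u)=\E v^2=\frac12$. For any other cone $v^2$ is $C^{1,1}$, and $2\E v^2=\E[x\cdot\nabla v^2]=\E\Delta v^2$. Together with \eqref{identities} and \eqref{Uk}, this gives
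\begin{equation}\label{Ev2}
\E v^2=s-a\,\eps(u),\qquad\qquad \eps(U_k)=\frac s{s+k-1}.
\end{equation}

\section{A logarithmic Sobolev inequality for orthonormal families}\label{sec:LSI}

\begin{theorem}\label{thm:LSI}
Let $\psi_1,\dots,\psi_m\in H^1(\Prob)$ be orthonormal in $L^2(\Prob)$, and set
\[
\rho=\frac1m\sum_{i=1}^m\psi_i^2,\qquad I=\E|\nabla\sqrt\rho|^2,\qquad A=\frac1m\sum_{i=1}^m\E|\nabla\psi_i|^2-I .
\]
Then, for every $t>0$,
\[
t(1-A)\le4I+\frac{2\ee^t}m .
\]
\end{theorem}

\begin{proof}
Let $\Psi=(\psi_1,\dots,\psi_m)$, and let $\omega=\Psi/|\Psi|$ on $\{\Psi\ne0\}$. Then $\E\rho=1$ and $A=\E[\rho|\nabla\omega|^2]$. For $\xi\in\R^m$ define
\[
\phi_\xi=\sqrt\rho\,\exp\Big(\frac{\sqrt t}2\,\xi\cdot\omega-\frac t4\Big),\qquad Z_\xi=\E\phi_\xi^2,
\]
with $\phi_\xi=0$ on $\{\Psi=0\}$. The function $\phi_\xi$ is a Lipschitz function of $\Psi$, so it lies in $H^1(\Prob)$. We will apply \eqref{gross} to $\phi_\xi$ and average over a standard Gaussian vector $\xi$. This average is denoted by $\langle\cdot\rangle$.

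Fix $x$ with $\Psi(x)\neq0$. Weighting the law of $\xi$ by $\exp(\sqrt t\,\xi\cdot\omega-t/2)$ shifts its mean to $\sqrt t\,\omega$. Since $\omega\cdot\p_j\omega=0$, the variable $\xi\cdot\p_j\omega$ is still centred after this shift, and has variance $|\p_j\omega|^2$. Hence
\[
\langle\phi_\xi^2\rangle=\rho,\qquad
\langle\phi_\xi^2\log\phi_\xi^2\rangle=\rho\log\rho+\frac t2\rho,\qquad
\langle|\nabla\phi_\xi|^2\rangle=|\nabla\sqrt\rho|^2+\frac t4\rho|\nabla\omega|^2 .
\]
As $\E[\rho\log\rho]\ge0$, the averaged inequality \eqref{gross} gives
\begin{equation}\label{averaged}
\frac t2-\langle Z_\xi\log Z_\xi\rangle\le2I+\frac t2A .
\end{equation}

We have $Z\log Z\le Z^2-Z$ and $\langle Z_\xi\rangle=1$. Also $\ee^{tz}-1\le tz+(\ee^t-1-t)z^2$ for $|z|\le1$. Therefore
\begin{align*}
\langle Z_\xi\log Z_\xi\rangle
&\le\iint\rho(x)\rho(\tilde x)\big(\ee^{t\,\omega(x)\cdot\omega(\tilde x)}-1\big)\,d\Prob(x)\,d\Prob(\tilde x)\\
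&\le t\,\big|\E[\rho\,\omega]\big|^2+(\ee^t-1-t)\,\big|\E[\rho\,\omega\otimes\omega]\big|^2 ,
\end{align*}
where the last norm is the Hilbert--Schmidt norm. By orthonormality $\E[\rho\,\omega\otimes\omega]=\mathrm{Id}/m$, whose squared norm is $1/m$. By Bessel's inequality,
\[
\big|\E[\rho\,\omega]\big|^2=\frac1m\sum_{i=1}^m\big(\E[\sqrt\rho\,\psi_i]\big)^2\le\frac1m .
\]
Thus $\langle Z_\xi\log Z_\xi\rangle\le\ee^t/m$, and the result follows from \eqref{averaged}.
\end{proof}

\section{Rigidity of almost constant cones}\label{sec:gap}

\begin{theorem}\label{thm:gap}
There is an absolute constant $C_0$ such that every cone with $\eps(u)\le\eps_0:=\ee^{-C_0\beta}$ is a rotation of $U_k$ for some $k\ge2\beta$.
\end{theorem}

\begin{proof}
Write $\eps=\eps(u)$. We take $C_0$ large, and $C$ denotes absolute constants in this proof. Since $\eps<\frac12$, the cone is neither a half-space solution nor a rotation of $U_1$. By Lemma \ref{lem:cones}, after discarding variables we may assume that $u>0$ in $\R^n\setminus\{0\}$ and $n\ge2$. We must show that $u$ is radial. The bound on $k$ then follows from \eqref{Ev2}.

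\medskip
\textit{Step 1: A coercivity estimate.}
By \eqref{poincare} and \eqref{Ev2}, the variance of $v$ is at most $\eps$ and $s(1-\eps)\le(\E v)^2\le s$. Hence
\begin{equation}\label{concentration}
\E(v-\sqrt s)^2\le\eps+s\eps^2\le2\eps .
\end{equation}
Let $\kappa=1/(20\beta)$. Where $|v-\sqrt s|\le\kappa$ we have $|V-a|\le\frac15$.

Given $O\in O(n)$, the function $\phi_O=u-u\circ O$ solves $\Delta\phi_O=V_O\phi_O$, where
\[
V_O=\int_0^1f'\big(\tau u+(1-\tau)\,u\circ O\big)\,d\tau
\]
lies between $V$ and $V\circ O$. By \eqref{concentration}, $|V_O-a|\le\frac15$ outside a set $D$ with $\Prob(D)\le C\beta^2\eps\le\ee^{-10a}$. On the functions $\phi\in H^1(\Prob)$ with $\E[V_O\phi^2]<\infty$ consider the quadratic form
\[
\cB_O(\phi)=\E\big[|\nabla\phi|^2+(V_O-\beta)\phi^2\big].
\]
Every $\beta$-homogeneous solution of $\Delta\phi=V_O\phi$ that is smooth outside the origin lies in the kernel of the associated bilinear form. In particular this holds for $\phi_O$.

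Applying \eqref{entropy} with $W=10a\chi_D$ we get
\[
a\,\E[\chi_D\phi^2]\le\tfrac15\E|\nabla\phi|^2+\tfrac1{10}\E\phi^2 .
\]
Since $V_O\ge a-\frac15-a\chi_D$, it follows that $\cB_O(\phi)\ge\frac45\E|\nabla\phi|^2-\frac{23}{10}\E\phi^2$. By \eqref{poincare},
\begin{equation}\label{coercive}
\cB_O(\phi)>0\qquad\text{whenever }\phi\ne0\text{ and }\phi\perp\mathcal P_2 .
\end{equation}

\medskip
\textit{Step 2: The cone is even.}
Take $O=-\mathrm{Id}$. Let $\chi:\R\to[0,1]$ be equal to $1$ for $|\tau-\sqrt s|\le\kappa/2$, equal to $0$ for $|\tau-\sqrt s|\ge\kappa$, and linear in between. Set
\[
\eta(x)=\chi(v(x))\chi(v(-x)),\qquad \zeta_e(x)=\eta(x)\,x\cdot e .
\]
Then $|\nabla\eta|\le C\beta$ and $\Prob(\eta\ne1)\le C\beta^2\eps$. By the Cauchy--Schwarz inequality,
\[
\|\zeta_e-x\cdot e\|^2_{H^1(\Prob)}\le C\beta^3\sqrt\eps\,|e|^2 .
\]
On the support of $\eta$ we have $V_O\le a+\frac15$. So, for $e\ne0$,
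\[
\cB_O(\zeta_e)\le\E|\nabla\zeta_e|^2-\tfrac95\E\zeta_e^2<0 .
\]
Suppose that $\phi_O\not\equiv0$. Then $\phi_O$ and the $\zeta_e$ span an $(n+1)$-dimensional space of odd functions on which $\cB_O\le0$. This space contains a non-zero function orthogonal to the linear functions. Being odd, that function is orthogonal to $\mathcal P_2$, which contradicts \eqref{coercive}. Hence $u$ is even.

\medskip
\textit{Step 3: The cone is even in each coordinate.}
By Step 2, the orthogonal projection of $u$ onto $\mathcal P_2$ is a constant plus a quadratic form. We rotate so that this form is diagonal. If $O$ is the reflection in a coordinate hyperplane, then $\phi_O\perp\mathcal P_2$ and $\cB_O(\phi_O)=0$. So $\phi_O\equiv0$ by \eqref{coercive}. Since $u$ is convex, it also follows that
\begin{equation}\label{monotone}
x_i\,\p_iu\ge0\qquad\text{for }i=1,\dots,n .
\end{equation}

\medskip
\textit{Step 4: The cone is radial.}
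Let $\psi=x_1\p_2u-x_2\p_1u$. This function is $\beta$-homogeneous and $J\psi=0$. It is odd in $x_1$ and in $x_2$, and even in the other variables.

We claim that $x_1x_2\psi$ does not change sign. Otherwise the two functions $\psi\,\chi_{\{\pm x_1x_2\psi>0\}}$ are non-zero and locally Lipschitz, and have the same symmetries as $\psi$. They vanish on complementary sets and $\psi$ is in the kernel of $\cB_{\mathrm{Id}}$, so $\cB_{\mathrm{Id}}$ vanishes on their span. A non-zero element of the span is orthogonal to $x_1x_2$, and by symmetry to all of $\mathcal P_2$. This contradicts \eqref{coercive}.

If $h$ is smooth outside the origin and homogeneous of degree $\mu>0$, integration by parts gives
\[
\E[\psi\,Jh]=(\mu-\beta)\,\E[\psi h].
\]
For $h=x_1\p_2u$ we have $\mu=\beta$ and $Jh=2\p_1\p_2u$, so $\E[\psi\,\p_1\p_2u]=0$. Taking next $h=\p_1\p_2u$ and using \eqref{identities}, we obtain
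\[
\E\big[\psi\,f''(u)\,\p_1u\,\p_2u\big]=-2\,\E[\psi\,\p_1\p_2u]=0 .
\]
By the claim and \eqref{monotone}, the first integrand does not change sign. Hence $\psi\,\p_1u\,\p_2u\equiv0$. All three factors are analytic in the connected set $\R^n\setminus\{0\}$, and the last two are not identically zero. Thus $\psi\equiv0$. The same argument applies to every pair of coordinates, so $u$ is radial.
\end{proof}

\section{Blow-down analysis}\label{sec:blowdown}

We first show that a cone with many test functions of energy $\beta-1$ is almost constant.

\begin{proposition}\label{prop:many}
Let $u$ be a cone. Suppose that $\psi_1,\dots,\psi_m\in H^1(\Prob)$ are orthonormal in $L^2(\Prob)$ and that
\begin{equation}\label{energy}
\sum_{i=1}^m\E\big[|\nabla\psi_i|^2+V\psi_i^2\big]\le ms .
\end{equation}
Then
\[
\eps(u)^2\le\frac{4\beta\,\ee^{2\beta+2}}{(\gamma-1)\,m}.
\]
\end{proposition}

\begin{proof}
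Let $\rho$, $I$ and $A$ be as in Theorem \ref{thm:LSI}, and put $\phi=\sqrt\rho$. Then $\E\phi^2=1$ and $\E[V\phi^2]<\infty$, so $\phi=0$ almost everywhere on $\{u=0\}$. Define
\[
g=I+\E[V\phi^2]-a,\qquad X^2=\E\Big|\nabla\phi-a\phi\frac{\nabla v}v\Big|^2,\qquad Y^2=\E\Big[\phi^2\frac{|\nabla v|^2}{v^2}\Big],
\]
with $X,Y\geq0$. Since $s-a=1$, hypothesis \eqref{energy} says that $g\le1-A$.

By \eqref{identities} and homogeneity, $h=v^a$ satisfies
\[
\Delta h-x\cdot\nabla h=\Big(V-a-2a\frac{|\nabla v|^2}{v^2}\Big)h\qquad\text{in }\{u>0\}.
\]
Testing this equation with $\phi^2/h$ gives
\begin{equation}\label{groundstate}
g=X^2+2aY^2 .
\end{equation}
To justify the test, first multiply $\phi$ by cut-off functions that vanish for large $|x|$ and for $v\le\delta$. The errors tend to zero because $|\nabla v|\le1$ and $\E[\phi^2/v^2]<\infty$.

By \eqref{groundstate} and the Cauchy--Schwarz inequality,
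\[
I\le(X+aY)^2\le\Big(1+\frac a2\Big)(X^2+2aY^2)=\frac\beta2\,g .
\]
Theorem \ref{thm:LSI} now gives $tg\le2\beta g+2\ee^t/m$. Choosing $t=2\beta+2$, we find
\begin{equation}\label{gsmall}
g\le\ee^{2\beta+2}/m .
\end{equation}

It remains to show that $\eps(u)^2\le4\beta g/(\gamma-1)$. We may assume that the right-hand side is less than $1$. Then $I<\frac18$, and \eqref{poincare} gives $\E\phi\ge\frac12$. Using $|\nabla v|\le1$ and $\E v^2\le s$,
\[
\tfrac12\eps(u)\le\E\phi\;\E|\nabla v|\le\E[\phi|\nabla v|]+\E|\phi-\E\phi|\le Y\sqrt s+\sqrt I .
\]
Hence $\frac14\eps(u)^2\le(s/a+\beta)g\le\beta^2g/a=\beta g/(\gamma-1)$, and \eqref{gsmall} finishes the proof.
\end{proof}

The partial derivatives of a global solution supply such test functions on one of its blow-downs.

\begin{proposition}\label{prop:blowdown}
If the constant $C$ in Theorem \ref{thm:main} is large enough, then the following holds. For every non-cylindrical global solution $u$ in $\R^n$ with $n\ge N(\gamma)$, there is $k\ge2\beta$ such that all blow-downs of $u$ are rotations of $U_k$.
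\end{proposition}

\begin{proof}
The matrix $M(R)=\E[\nabla u_R\otimes\nabla u_R]$ is positive definite, because $u$ is not cylindrical. It is bounded for $R\ge1$ by Lemma \ref{lem:basic}(ii).

For $\psi=\p_eu_R$ we have $R\,\p_R\psi=x\cdot\nabla\psi-s\psi$. Lemma \ref{lem:basic}(i) gives
\[
\E[\psi\,x\cdot\nabla\psi]=\E\big[|\nabla\psi|^2+f'(u_R)\psi^2\big].
\]
Let $\psi_1^R,\dots,\psi_n^R$ be an $L^2(\Prob)$-orthonormal basis of $\{\p_eu_R:e\in\R^n\}$. Then
\[
\frac R2\,\frac d{dR}\log\det M(R)=\sum_{i=1}^n\E\big[|\nabla\psi_i^R|^2+f'(u_R)(\psi_i^R)^2\big]-ns .
\]
Since $\det M$ is bounded above, the left-hand side is at most $o(1)$ along some sequence $R_j\to\infty$.

Pass to a subsequence along which $u_{R_j}$ converges to a cone $u_\infty$, and $\psi_i^{R_j}\to\psi_i$ weakly in $H^1(\Prob)$, strongly in $L^2(\Prob)$ and almost everywhere. The $\psi_i$ are orthonormal. By Fatou's lemma they satisfy \eqref{energy} for $u_\infty$ with $m=n$. If $C$ is large, Proposition \ref{prop:many} gives $\eps(u_\infty)<\eps_0$. By Theorem \ref{thm:gap}, $u_\infty$ is a rotation of $U_k$ with $k\ge2\beta$.

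Finally, $\eps(\cdot)$ is continuous on the connected set of blow-downs. By Theorem \ref{thm:gap} and \eqref{Ev2}, its values below $\eps_0$ form a finite set. So it is constant on the set of blow-downs, and all of them are rotations of the same $U_k$.
\end{proof}

This already proves the assertion about cones in Theorem \ref{thm:main}.

\section{Growth estimates of $u-U$}\label{sec:growth}

From now on $k\ge2\beta$ is fixed, and constants may depend on $n$, $\gamma$ and the solutions involved. We write $x=(x',y)\in\R^k\times\R^{n-k}$ and
\[
r=|x'|,\qquad U=U_k,\qquad V_U=f'(U)=\frac{a(\beta+k-2)}{r^2}.
\]

\subsection{Jacobi fields}
A \emph{Jacobi field} is an $H^1_\loc$ weak solution of $\Delta\psi=V_U\psi$. Since $k\ge5$, Hardy's inequality controls the potential, and the axis $\{r=0\}$ has zero capacity. So it suffices to check the equation off the axis. The modulus of a Jacobi field is subharmonic, and hence locally bounded.

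The operator $-\Delta_S+V_U$ on the sphere has discrete spectrum. Its eigenfunctions extend to homogeneous Jacobi fields of degrees $0<d_1\le d_2\le\cdots\to\infty$, which we call the \emph{degrees}. Every Jacobi field in a ball centred at the origin is an orthogonal sum of homogeneous ones. With $\|\phi\|_R^2=|B_R|^{-1}\int_{B_R}\phi^2$, we therefore have
\begin{equation}\label{parseval}
\|\psi\|_R^2=\sum_ic_i^2R^{2d_i}.
\end{equation}

\begin{lemma}\label{lem:jacobi}
We have $a<\mu_0<\mu_1=s<\mu_0+1<\mu_2<\beta<\mu_3$. The homogeneous Jacobi fields of degree at most $\beta$ are spanned by
\[
r^{\mu_0},\qquad \p_{x_i}U,\qquad r^{\mu_0}y_l,\qquad r^{\mu_2-2}x'\cdot Qx',\qquad y_l\,\p_{x_i}U,
\]
where $i\le k$ and $Q$ is symmetric with zero trace. Their degrees are $\mu_0$, $s$, $\mu_0+1$, $\mu_2$ and $\beta$ respectively.
\end{lemma}

\begin{proof}
Substituting in \eqref{muj} shows that $\mu_0>a$, $\mu_1=s$ and $\mu_2<\beta$, and that $\mu_3>\beta$ because $k>2\beta-7$. Moreover $(\mu_2-\mu_0)(\mu_2+\mu_0+k-2)=2k$, and the second factor is less than $2\beta+k\le2k$. So $\mu_2>\mu_0+1$.

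The homogeneous Jacobi fields that do not depend on $y$ are $r^{\mu_j}Y_j(x'/r)$, with $Y_j$ a spherical harmonic of order $j$. If $\psi$ is any homogeneous Jacobi field, difference quotients show that $\p_{y_l}\psi$ is a Jacobi field whose degree is smaller by one. Hence $\psi$ is a polynomial in $y$ of some degree $d$. Its top coefficients are Jacobi fields independent of $y$, so the degree of $\psi$ is $\mu_j+d$ for some $j$. If this is at most $\beta$, then $d\le1$ because $\mu_0>\beta-2$. Then all the coefficients of $\psi$ are Jacobi fields, and the list follows.
\end{proof}

\subsection{Uniqueness of the blow-down}

\begin{lemma}[Three balls]\label{lem:three}
Let $u$ be a global solution whose blow-downs are rotations of $U$, and let $\mu$ not be a degree. There is $R_0$ such that for all $R\ge R_0$ and all $\phi=\p_eu$,
\[
\|\phi\|_{2R}\ge2^\mu\|\phi\|_R\quad\Longrightarrow\quad\|\phi\|_{4R}\ge2^\mu\|\phi\|_{2R}.
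\]
If $u_R\to U$, the same holds for $\phi=u-U$.
\end{lemma}

\begin{proof}
Suppose that the implication fails for $\phi_j$ at $R_j\to\infty$. After a rotation and passing to a subsequence, $u_{R_j}\to U$. By Lemma \ref{lem:basic}(i), the functions $\phi_j(R_j\cdot)/\|\phi_j\|_{2R_j}$ are bounded in $H^1_\loc(B_4)$. They solve linear equations whose potentials converge to $V_U$ locally uniformly off the axis. So a subsequence converges in $L^2_\loc(B_4)$ to a Jacobi field $\psi$ with
\[
\|\psi\|_2=1,\qquad\|\psi\|_1\le2^{-\mu},\qquad\|\psi\|_4\le2^\mu .
\]
By \eqref{parseval},
\[
2\ge4^\mu\|\psi\|_1^2+4^{-\mu}\|\psi\|_4^2=\sum_ic_i^2\,4^{d_i}\big(4^{\mu-d_i}+4^{d_i-\mu}\big)>2,
\]
which is a contradiction.
\end{proof}

We will use the following consequence. If $\phi=O(R^{\tilde\mu})$ with $\tilde\mu<\mu$, then $\|\phi\|_{2R}\le2^\mu\|\phi\|_R$ for all $R\ge R_0$. We fix a number $\mu_*\in(\mu_0,s)$.

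\begin{proposition}\label{prop:reduction}
Let $u$ be a non-cylindrical global solution in $\R^n$ whose blow-downs are rotations of $U$. Then $n\in\{k,k+1\}$ and, after a rotation, $u_R\to U$. If $n=k+1$, then $\p_yu=O(R^{\mu_*})$.
\end{proposition}

\begin{proof}
Choose $\mu\in(s,\mu_0+1)$. Since $\p_eu=O(R^s)$, we have $\|\p_eu\|_{2R}\le2^\mu\|\p_eu\|_R$ for all $e$ and all $R\ge R_0$.

For large $R_j=2^j$, take a basis of $\{\p_eu:e\in\R^n\}$ that is orthonormal for $\|\cdot\|_{R_j}$, and rescale it by $R_j$. As in Lemma \ref{lem:three}, after a rotation a subsequence of these bases converges in $L^2_\loc(\R^n)$ to $n$ orthonormal Jacobi fields of growth $O(R^\mu)$. By Lemma \ref{lem:jacobi}, they lie in the span of $r^{\mu_0}$ and the $\p_{x_i}U$. So $n\le k+1$. If $n=k$ there is nothing more to prove.

If $n=k+1$, the span of the limits contains $r^{\mu_0}$. So there are unit vectors $e_j$ with $\|\p_{e_j}u\|_{2R}<2^{\mu_*}\|\p_{e_j}u\|_R$ at $R=R_j$. By Lemma \ref{lem:three}, the same inequality holds at every dyadic $R$ between a fixed radius and $R_j$. A limit point $e$ of the $e_j$ therefore satisfies $\|\p_eu\|_R=O(R^{\mu_*})$, and $\p_eu=O(R^{\mu_*})$ by subharmonicity. Since $\mu_*<s$, every blow-down is invariant in the direction $e$. This determines the blow-down.
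\end{proof}

From now on $n=k+1$. Let $\cS$ be the set of global solutions in $\R^k\times\R$ with $u_R\to U$. It includes the solutions in $\R^k$ with blow-down $U_k$, viewed as independent of $y$. A cylindrical element of $\cS$ can only be invariant in the $y$-direction. So Proposition \ref{prop:reduction} gives
\begin{equation}\label{dy}
\p_yu=O(R^{\mu_*})\qquad\text{for every }u\in\cS .
\end{equation}

\begin{proposition}\label{prop:rate}
There is $\delta>0$ such that $u-U=O(R^{\beta-\delta})$ for every $u\in\cS$.
\end{proposition}

\begin{proof}
Let $\phi=u-U\not\equiv0$. Choose $\mu<\beta$ with $\mu>\max\{\mu_2,\mu_*+1\}$, and choose $\mu'>\beta$ so that $\beta$ is the only degree in $[\mu,\mu']$. If $\|\phi\|_{2R}\le2^\mu\|\phi\|_R$ for all large dyadic $R$, the result holds with $\delta=\beta-\mu$.

Otherwise Lemma \ref{lem:three} gives, for all large dyadic $R$,
\[
2^\mu\|\phi\|_R\le\|\phi\|_{2R}\le2^{\mu'}\|\phi\|_R .
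\]
Along a dyadic sequence, $\phi(R\,\cdot)/\|\phi\|_R$ then converges to a non-zero Jacobi field $\psi$. The limit satisfies these inequalities at every dyadic radius, so by \eqref{parseval} it is homogeneous of degree $\beta$. On the other hand $\|\phi\|_R\ge cR^\mu$, while $R\,\p_y\phi=O(R^{\mu_*+1})$ by \eqref{dy}. Hence $\p_y\psi=0$, which contradicts Lemma \ref{lem:jacobi}.
\end{proof}

\section{Refined blow-down and matching}\label{sec:matching}

For $g\in C(S)$, let $h_g$ be the Jacobi field in $B_1$ obtained by extending the eigenfunction expansion of $g$ homogeneously. It is the limit as $L\to\infty$ of the solutions of $\Delta h=\min\{V_U,L\}h$ with boundary values $g$. So it attains these values off the axis, and $|h_g|$ is bounded by the harmonic extension of $|g|$. We write $\|g\|$ for the supremum norm and define
\[
(Tg)(\theta)=h_g(\theta/2),\qquad\theta\in S .
\]

\begin{lemma}\label{lem:linear}
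There are $\sigma,C>0$ with the following property. Let $u_1,u_2\in C(\overline{B_1})$ be solutions in $B_1$ with $|u_i-U|\le\epsilon$, and suppose that $u_2=(u_1+g)_+$ on $S$. Then
\[
|u_2-u_1-h_g|\le C\epsilon^\sigma\|g\|\qquad\text{in }\overline{B_{1/2}} .
\]
Moreover, $T$ extends to a compact operator from $L^2(S)$ to $C(S)$.
\end{lemma}

\begin{proof}
Let $\phi=(u_2-u_1)/\|g\|$ and $h=h_g/\|g\|$. Then $|\phi|,|h|\le1$, so we may assume that $\epsilon$ is small. Put $\eta=\epsilon^{1/(\beta+3)}$.

In $\{r\ge\eta\}$ we have $|u_i/U-1|\le C\eta^3$. Hence $\phi=h$ on $S\cap\{r\ge\eta\}$, and $|(\Delta-V_U)(\phi-h)|\le C\eta$ in $B_1\cap\{r>\eta\}$. The function $1/r$ is superharmonic and $V_U\ge c>0$ in $B_1$. Comparison with $2\eta/r+C\eta$ gives
\begin{equation}\label{far}
|\phi-h|\le C\eta/r\qquad\text{in }B_1\cap\{r>\eta\}.
\end{equation}

Next, $u_i\le C(r^2+\eta^2)^{\beta/2}$ and $f$ is concave, so $\Delta|\phi|\ge c\,(r^2+\eta^2)^{-1}|\phi|$ in $B_1$. The same holds for $|h|$. For $|y_0|\le\frac12$ and a small fixed $\tau>0$, the function
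\[
(r^2+\eta^2)^{\tau/2}+\tau|y-y_0|^2
\]
is a supersolution of this inequality, and is bounded below on $S$ by a positive constant. Comparing, and evaluating at $y=y_0$, we obtain
\begin{equation}\label{near}
|\phi|+|h|\le C(r+\eta)^\tau\qquad\text{in }\overline{B_{1/2}} .
\end{equation}
We use \eqref{far} for $r\ge\sqrt\eta$ and \eqref{near} for $r\le\sqrt\eta$. This proves the estimate.

For the last assertion, $|h_g|\le C\|g\|_{L^2(S)}$ in $B_{3/4}$. The same barrier in $B_{3/4}$, with $\eta\to0$, gives $|h_g|\le Cr^\tau\|g\|_{L^2(S)}$ in $\overline{B_{1/2}}$. Together with interior estimates off the axis, this gives equicontinuity.
\end{proof}

We need one fact about linear recursions. Let $\nu$ not be a degree, and let $\Pi$ be the orthogonal projection onto the eigenfunctions of degree less than $\nu$. The operator $T$ multiplies eigenfunctions of degree $d$ by $2^{-d}$. So there are $\nu_-<\nu<\nu_+$ such that, as operators on $C(S)$ and for $j\geq0$,
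\[
\|T^j(1-\Pi)\|\le C2^{-j\nu_+},\qquad\|T^{-j}\Pi\|\le C2^{j\nu_-}.
\]
Given $(\cE_j)_{j>j_0}$ in $C(S)$ with $\|\cE_j\|\le K2^{j\nu}$, define for $j\ge j_0$
\begin{equation}\label{LP}
z_j=\sum_{i>j}T^{i-j-1}(1-\Pi)\cE_i-\sum_{j_0<i\le j}T^{i-j-1}\Pi\cE_i .
\end{equation}
Then, with $C$ independent of $j_0$,
\begin{equation}\label{LPbound}
z_{j-1}=Tz_j+\cE_j,\qquad\|z_j\|\le CK2^{j\nu}.
\end{equation}

\begin{proposition}\label{prop:leading}
Let $\phi\not\equiv0$ be the difference of two elements of $\cS$, or let $\phi=\p_yu\not\equiv0$ with $u\in\cS$. Then there is a non-zero homogeneous Jacobi field $\psi$, of degree $\mu<\beta$, such that $\phi=\psi+o(R^\mu)$.
\end{proposition}

\begin{proof}
Let $g_j=\phi(2^j\cdot)|_S$. By Proposition \ref{prop:rate} and Lemma \ref{lem:linear},
\begin{equation}\label{onestep}
|\phi(2^j\cdot)-h_{g_j}|\le C2^{-j\delta\sigma}\|g_j\|\qquad\text{in }\overline{B_{1/2}} .
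\end{equation}
For $\phi=\p_yu$, this follows by applying the lemma to $u$ and its translates in $y$ and passing to the limit in the difference quotients. In particular $g_{j-1}=Tg_j+\cE_j$ with $\|\cE_j\|\le C2^{-j\delta\sigma}\|g_j\|$.

Suppose that $\phi=O(R^\lambda)$. This holds for some $\lambda<\beta$. Choose $\nu\in(\lambda-\delta\sigma,\lambda-\delta\sigma/2)$ which is not a degree, and let $z_j$ be given by \eqref{LP}. The sequence $g_j-z_j$ solves the recursion with zero error and is $O(2^{j\lambda})$. Expanding in eigenfunctions, we see that it equals $\tilde\psi(2^j\cdot)$, where $\tilde\psi$ is a finite sum of homogeneous Jacobi fields of degree at most $\lambda$. By \eqref{onestep} and \eqref{LPbound},
\[
\phi=\tilde\psi+O(R^\nu).
\]
If $\tilde\psi$ has a component of degree greater than $\nu$, its top component is the required $\psi$. Otherwise $\phi=O(R^\nu)$, and we repeat the argument with $\nu$ in place of $\lambda$. The process must stop, since a negative exponent would force the subharmonic function $|\phi|$ to vanish.
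\end{proof}

Conversely, every Jacobi field of degree less than $\beta$ occurs in this way.

\begin{proposition}\label{prop:existence}
Let $u\in\cS$ and let $\psi$ be a homogeneous Jacobi field of degree $\mu<\beta$. Then there is $\tilde u\in\cS$ with $\tilde u=u+\psi+o(R^\mu)$.
\end{proposition}

\begin{proof}
Decrease $\delta$ so that $\mu\le\beta-\delta$, and choose $\nu\in(\mu-\delta\sigma,\mu)$ which is not a degree. Let $\mathcal K$ be the set of sequences $(z_j)_{j\ge j_0}$ in $C(S)$ with $\|z_j\|\le2^{j\nu}$. It is closed and convex in the product topology.

Given $z\in\mathcal K$, let $g_j=\psi(2^j\cdot)+z_j$. Let $u^j$ be the solution in $B_{2^j}$ with boundary values $(u+g_j(2^{-j}\cdot))_+$, and put
\[
\cE_j=(u^j-u)(2^{j-1}\cdot)|_S-Tg_j .
\]
By comparison, $|u^j-u|\le\|g_j\|\le C2^{j\mu}$. So Lemma \ref{lem:linear} applies, after rescaling, with $\epsilon=C2^{-j\delta}$. It gives
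\[
\|\cE_j\|\le C2^{j(\mu-\delta\sigma)}\le C2^{j_0(\mu-\delta\sigma-\nu)}\,2^{j\nu}.
\]
For large $j_0$, formula \eqref{LP} therefore defines a map from $\mathcal K$ to itself.

Each $\cE_j$ depends continuously on $z_j$. It ranges in a precompact set, by interior estimates and the compactness of $T$. The series in \eqref{LP} converge uniformly on $\mathcal K$. So the map is continuous with precompact image, and has a fixed point by the Schauder--Tychonoff theorem.

At the fixed point, $g_{j-1}=Tg_j+\cE_j=(u^j-u)(2^{j-1}\cdot)$. Thus $u^j$ and $u^{j-1}$ agree on $\p B_{2^{j-1}}$, and hence in $B_{2^{j-1}}$. Together they define a global solution $\tilde u$. Lemma \ref{lem:linear} and the bound on $z_j$ give $\tilde u-u=\psi+O(R^\nu)$.
\end{proof}

\section{Proof of Theorems \ref{thm:families} and \ref{thm:main}}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:families}]
We will describe all elements of $\cS$.

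\medskip
\textit{Step 1: The parameters.}
Let $u\in\cS$. By Proposition \ref{prop:leading} and Lemma \ref{lem:jacobi}, there is a unique $Q$ for which \eqref{expansion} holds. Using also \eqref{dy}, there is a unique $b\in\R$ with
\[
\p_yu=-b\,r^{\mu_0}+o(R^{\mu_0}),
\]
and $b=0$ if and only if $u$ is independent of $y$. Integrating in $y$ gives
\begin{equation}\label{integrated}
u(x',y+t)-u(x',y)=-b\,t\,r^{\mu_0}+|t|\,o(R^{\mu_0})\qquad\text{for }|t|\le R .
\end{equation}
Translations do not change $(Q,b)$, since $\nabla u=O(R^s)$ and $s<\mu_2$.

Suppose that $u,\tilde u\in\cS$ have parameters $(Q,b)$ and $(Q,\tilde b)$. Proposition \ref{prop:leading} and \eqref{integrated} give
\begin{equation}\label{bdiff}
\tilde u-u=-(\tilde b-b)\,r^{\mu_0}y+o(R^{\mu_0+1}).
\end{equation}
Starting from $U$, apply Proposition \ref{prop:existence} with $\psi=r^{\mu_2-2}x'\cdot Qx'$, and then again with a multiple of $r^{\mu_0}y$. By \eqref{bdiff}, every pair $(Q,b)$ is attained.

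\medskip
\textit{Step 2: Centring.}
The function $\check u(x',y)=u(-x',y)$ has the same parameters as $u$. By \eqref{bdiff} and Proposition \ref{prop:leading}, there is $z\in\R^k\times\{0\}$ with
\[
u-\check u=z\cdot\nabla U+o(R^s).
\]
Since $u_R\to U$ in $C^1_\loc$, we have $u(\cdot-z/2)=u-\frac12z\cdot\nabla U+o(R^s)$. After replacing $u$ by this translate, $u-\check u=o(R^s)$. If this difference were non-zero, its leading term would be a multiple of $r^{\mu_0}$. That is impossible for a function which is odd in $x'$. So every element of $\cS$ is even in $x'$ after a translation.

\medskip
\textit{Step 3: Uniqueness and symmetry.}
Let $u,\tilde u\in\cS$ be even in $x'$, with the same parameters. The leading term of their difference has degree less than $\mu_0+1$ and is even in $x'$. So
\begin{equation}\label{cdiff}
\tilde u-u=c\,r^{\mu_0}+o(R^{\mu_0})
\end{equation}
for some $c\in\R$, and $c=0$ only if $\tilde u=u$.

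If $b\ne0$, then by \eqref{integrated} a translation in $y$ makes $c=0$. This gives the existence and uniqueness of $P_{Q,b}$.

If $b=0$, Proposition \ref{prop:existence} gives for each $c$ a solution $\tilde u$ satisfying \eqref{cdiff}. It has the same parameters as $u$. It is even, because its odd part is $o(R^{\mu_0})$. This gives the family $E_{Q,c}$.

Finally, let $O\in O(k)$ commute with $Q$, and take $\tilde u(x',y)=u(Ox',y)$. Then $\tilde u-u$ has zero mean on spheres centred at the origin. So $c=0$ in \eqref{cdiff}, and $u$ is invariant under $O$.

\medskip
\textit{Step 4: Qualitative properties.}
Lemma \ref{lem:thin} applies to $(E_{Q,c}-E_{Q,\tilde c})_-$ for $c>\tilde c$, and to $(\p_yP_{Q,b})_+$. This gives the ordering and the monotonicity.

For $u\in\cS$, the function $(\p_e^2u)_-$ is subharmonic by \eqref{identities}. If $e$ is not parallel to the axis, then $\p_e^2U>0$ off the axis, and Lemma \ref{lem:thin} gives $\p_e^2u\ge0$. So $u$ is convex. The coincidence set of $E_{Q,c}$ is compact by \eqref{expansion}.

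It remains to consider the coincidence set of $u=P_{Q,b}$. The decreasing limit $w(x')=\lim_{y\to\infty}u(x',y)$ is a global solution in $\R^k$. Suppose that $w\not\equiv0$, and let $w_\infty\le U$ be one of its blow-downs. Green's identity on the unit sphere of $\R^k$ gives
\[
\int\big(Uf(w_\infty)-w_\infty f(U)\big)=0 .
\]
The integrand is non-negative, and is positive where $0<w_\infty<U$. Hence $w_\infty=U$, so that $w\in\cS$. The leading term of $u-w\ge0$ is a non-negative Jacobi field, and thus a multiple of $r^{\mu_0}$. This gives $u-w=O(R^{\mu_0})$, which contradicts \eqref{integrated} with $t=R$.

Therefore $w\equiv0$. By Lemma \ref{lem:basic}(iii), $u$ vanishes on the unit ball centred at $(0,y)$ for all large $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ be a non-cylindrical global solution in $\R^n$ with $n\ge N(\gamma)$. By Proposition \ref{prop:blowdown}, its blow-downs are rotations of $U_k$ for some $k\ge2\beta$. By Proposition \ref{prop:reduction}, $n\in\{k,k+1\}$ and, after a rotation, $u\in\cS$.

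If $n=k$, then $b=0$. If $n=k+1$, then $b\ne0$, and after a reflection in $y$ we have $b>0$. Steps 2 and 3 of the previous proof show that $u$ is a translate of some $E_{Q,c}$ in the first case, and of $P_{Q,b}$ in the second. A cone is its own blow-down, so a non-cylindrical cone equals $U_n$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:cones}}\label{app:cones}

In dimension one the cones are $x_+^\beta$, $x_-^\beta$ and $|x|^\beta$. After discarding variables, we may therefore assume that $u$ is non-cylindrical and $n\ge2$. We must show that $u$ is convex and positive on $S$. Let $\Omega=S\cap\{u>0\}$.

Let $h$ and $\psi$ be homogeneous of the same degree $\mu>0$ and smooth in $\{u>0\}$. Assume that $\psi$ is continuous and vanishes on $\{u=0\}$. Assume also that in $\Omega$ we have $h>0$, $J\psi\ge0$ and $Jh\le-Wh$, with $W\ge0$. We claim that
\begin{equation}\label{picone}
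\int_\Omega h^2|\nabla_S(\psi_+/h)|^2+W\psi_+^2=0 .
\end{equation}
Indeed, let $\lambda=\mu(\mu+n-2)$. The function $\psi_\delta=(\psi-\delta)_+$ on $S$ has compact support in $\Omega$. Testing the inequality for $h$ with $\psi_\delta^2/h$, and the one for $\psi$ with $\psi_\delta$, gives
\begin{align*}
\int_\Omega h^2|\nabla_S(\psi_\delta/h)|^2+W\psi_\delta^2
&\le\int_\Omega|\nabla_S\psi_\delta|^2+(V-\lambda)\psi_\delta^2\\
&\le\int_\Omega(\lambda-V)(\psi-\psi_\delta)\psi_\delta\le\lambda\delta\int_\Omega\psi_\delta .
\end{align*}
Letting $\delta\to0$ proves \eqref{picone}.

Take first $\psi=-\p_e^2u$ and $h=v^a$. By \eqref{identities} we may use $W=2a|\nabla v|^2/v^2$, which is at least $2a$ in $\Omega$. So $\psi_+=0$, and $u$ is convex.

Suppose now that $u(e)=0$ for some $e\in S$. By convexity $\p_eu\le0$. The set $\{u=0\}$ is a closed convex cone. It contains no line, because $u$ is not cylindrical, so $\Omega$ is connected. By the strong maximum principle, $h=-\p_eu>0$ in $\Omega$. Applying \eqref{picone} with $\psi=\pm\p_{e'}u$ and $W=0$, we find that every $\p_{e'}u$ is a multiple of $\p_eu$. Since $n\ge2$, this makes $u$ cylindrical, a contradiction. \qed

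\section{Proof of Theorem \ref{thm:sharp}}\label{app:sharp}

Let $\lambda=\beta(\beta+n-2)$, and let $\varsigma$ be the uniform probability measure on $S$. We maximise
\[
\mathcal R(\varphi)=\frac{\int_S(\lambda\varphi^2-|\nabla_S\varphi|^2)\,d\varsigma}{\big(\int_S|\varphi|^\gamma\,d\varsigma\big)^{2/\gamma}}
\]
over the non-zero $\varphi\in H^1(S)$ that are invariant under all permutations and sign changes of the coordinates. Constants have $\mathcal R=\lambda>0$.

For each $\delta>0$ we have $\|\varphi\|_{L^2}^2\le\delta\|\nabla_S\varphi\|_{L^2}^2+C_\delta\|\varphi\|_{L^\gamma}^2$. So a maximising sequence with $\|\varphi\|_{L^\gamma}=1$ is bounded in $H^1$, and a non-negative maximiser exists. It solves
\[
\Delta_S\varphi+\lambda\varphi=\mathcal R(\varphi)\,\varphi^{\gamma-1}.
\]
Hence a multiple of its $\beta$-homogeneous extension is a cone. The symmetry group acts irreducibly on $\R^n$, so this cone is not cylindrical. As $n\geq2$, it is positive outside the origin by Lemma \ref{lem:cones}. It remains to find a competitor with $\mathcal R>\lambda$.

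Let $\ell(x)=\max_i|x_i|$ and $\varphi=\ell^\beta$. Put
\[
m_p=\int_S\ell^p\,d\varsigma=\frac{\E\ell^p}{\E|x|^p}.
\]
Since $\ell$ is convex and $|\nabla\ell|=1$ almost everywhere, $\Delta\ell^{2\beta}\ge2\beta(2\beta-1)\ell^{2s}$ in distributions. Gaussian integration by parts gives $\E\ell^{2\beta}\ge(2\beta-1)\E\ell^{2s}$. As $\E|x|^{2\beta}=(n+2s)\E|x|^{2s}$, this means that
\[
(n+2s)\,m_{2\beta}\ge(2\beta-1)\,m_{2s}.
\]
On $S$ we have $|\nabla_S\varphi|^2=\beta^2(\ell^{2s}-\ell^{2\beta})$. Also $\lambda+\beta^2=\beta(n+2s)$, $\gamma\beta=2s$ and $2/\gamma=1+1/s$. Therefore
\[
\mathcal R(\varphi)=\frac{\beta(n+2s)\,m_{2\beta}-\beta^2m_{2s}}{m_{2s}^{1+1/s}}\ge\beta s\,m_{2s}^{-1/s}.
\]

The elementary bound $|t|^{2s}\le(2s/\ee^2)^s\,\ee^{\sqrt{2s}\,|t|}$ gives $\E|x_1|^{2s}\le2(2s/\ee)^s$. By Jensen's inequality $\E|x|^{2s}\ge n^s$. Hence $m_{2s}\le2n\,(2s/(\ee n))^s$. If $n\le\frac16(\ee/2)^s$, we conclude that
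\[
\mathcal R(\varphi)\ge\beta n\,\frac\ee2\,(2n)^{-1/s}\ge\beta n\,3^{1/s}>\beta n\Big(1+\frac1s\Big).
\]
For $n\ge s^2$ the right-hand side is at least $\beta(n+s)>\lambda$. \qed

\end{document}
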